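\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\id}{id}

\title[Smoothing and parametrization of metric manifolds]{Smoothing and H\"older parametrization of linearly locally contractible metric manifolds}
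\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every doubling, linearly locally contractible (LLC) metric manifold of dimension $n\ge5$ can be smoothed at all scales simultaneously. At scale $r$ it is modelled by a Riemannian metric $g_r$ with curvature bounded by $C/r^2$, injectivity radius at least $r/C$, and $|\partial_rg_r|\le C/r$. It follows that the space has a H\"older parametrization which is a uniform limit of homeomorphisms. All constants depend only on the dimension and on the doubling and LLC constants.

As an application, every geodesic, Ahlfors $n$-regular, LLC metric $n$-manifold, $n\ge 5$, is a limit of Riemannian manifolds which are Ahlfors regular and LLC with uniform constants, and we characterize all such limits. The smoothing theorem fails in dimension four.
\end{abstract}

\maketitle

\section{Introduction}

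\subsection{Background}
The uniformization problem for metric spaces asks when a metric manifold can be parametrized by a smooth one with quantitative control. The standard hypotheses are linear local contractibility (LLC) and a bound on size, either the doubling condition or Ahlfors regularity. Semmes \cite{S1} proved that Ahlfors $n$-regular LLC $n$-manifolds support a Poincar\'e inequality, and Bonk--Kleiner \cite{BK} proved that Ahlfors $2$-regular LLC $2$-spheres are quasisymmetric to the round sphere. In higher dimensions the parametrization problem is known mainly for its counterexamples. Semmes \cite{S2} found Ahlfors regular LLC $3$-spheres without quasisymmetric parametrizations, and examples in all higher dimensions followed \cite{HW,PV}.

\medskip Closely tied to parametrization is approximation. Ntalampekos--Romney \cite{NR1,NR2} approximated metric surfaces of finite area by polyhedral surfaces with controlled area. They deduced that such a surface has a weakly quasiconformal parametrization, which is a uniform limit of homeomorphisms but need not be injective; see also \cite{MW}. Using the metric fundamental class of Basso--Marti--Wenger \cite{BMW}, Marti--Soultanis \cite[Corollary 1.3]{MS} obtained an approximation theorem in all dimensions: an oriented LLC metric manifold of finite volume and finite Nagata dimension is a limit of bi-Lipschitz manifolds with controlled volume. Their theorem does not control the LLC, doubling or Ahlfors regularity constants of the approximating spaces, and it provides no parametrization.

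\medskip Two other lines of work are relevant. Ferry--Okun \cite{FO} approximate geodesic metrics on manifolds by Riemannian metrics with a common contractibility function, but without doubling or upper volume bounds. Ntalampekos \cite{N} and Cattalani \cite{C} obtain smooth approximations with uniform constants for spaces that already have a quasisymmetric parametrization.

\medskip In this paper we prove a parametrization theorem, and an approximation theorem with uniform constants, for all doubling LLC manifolds of dimension at least five. Both come from one structure theorem. At each scale such a space looks like a Riemannian manifold of bounded geometry, and the manifolds belonging to consecutive scales are uniformly bi-Lipschitz diffeomorphic.

\subsection{Main results}
Throughout, $M$ is a closed, connected, smooth $n$-manifold, not necessarily orientable. Our hypotheses are only needed below a given scale.

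\begin{definition}
Let $\Lambda\ge2$ and $R>0$. A metric space $X$ is \emph{$(\Lambda,R)$-controlled} if every ball $B(x,r)$ with $r\le R$ is contractible in $B(x,\Lambda r)$ and can be covered by at most $\Lambda$ balls of radius $r/2$. It is \emph{$(\Lambda,R)$-regular} if, in addition,
\[
\Lambda\inv r^n\le\Ha^n(B(x,r))\le\Lambda r^n,\qquad x\in X,\ 0<r\le R.
\]
\end{definition}

The case of main interest below is that $\varrho$ is a homeomorphism. Cell-like maps are recalled in Section \ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $n\ge5$ and $\Lambda\ge2$. There are $C\ge1$ and $\alpha\in(0,1)$, depending only on $n$ and $\Lambda$, with the following property. Let $(X,d)$ be $(\Lambda,R)$-controlled, and let $\varrho\colon M\to X$ be a homeomorphism or, more generally, a cell-like map. Then there are a smooth family of Riemannian metrics $g_r$ on $M$, $0<r\le R/C$, and a map $f\colon M\to X$ such that, for all such $r$ and all $u,v\in M$:
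\begin{enumerate}
\item $|\sec(g_r)|\le Cr^{-2}$, $\inj(g_r)\ge r/C$, and $|\partial_rg_r|_{g_r}\le C/r$;
\item if $d(f(u),f(v))\le r$, then $d_{g_r}(u,v)\le Cr$;
\item if $d_{g_r}(u,v)\le r$, then $d(f(u),f(v))\le Cr^{1-\alpha}d_{g_r}(u,v)^\alpha$;
\item $f$ is a uniform limit of maps $\varrho\circ\Psi_k$, where the $\Psi_k$ are diffeomorphisms of $M$. In particular, $f$ is cell-like.
\end{enumerate}
\end{theorem}

Thus every doubling LLC metric manifold of dimension $n\ge5$ has a H\"older parametrization which, like that of \cite{NR1,NR2}, is a uniform limit of homeomorphisms. One cannot ask for a homeomorphism with a controlled inverse, and the theorem is false for $n=4$; see Appendix \ref{sec:examples}. We do not know whether it holds for $n=3$.

\medskip Our second result is the approximation theorem.

\begin{theorem}\label{thm:approx}
Let $n$, $X$ and $\varrho$ be as in Theorem \ref{thm:main}. There are $\Lambda'=\Lambda'(n,\Lambda)$ and metrics $d_k$ on $M$, each bi-Lipschitz equivalent to a Riemannian metric, such that $d_k(u,v)\to d(\varrho(u),\varrho(v))$ uniformly and the following hold.
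\begin{enumerate}
\item Each $(M,d_k)$ is $(\Lambda',R/\Lambda')$-controlled.
\item If $X$ is $(\Lambda,R)$-regular, then each $(M,d_k)$ is $(\Lambda',R/\Lambda')$-regular.
\item If $\Ha^n(X)<\infty$ and $\Ha^n(B(x,r))\ge cr^n$ for all $x$ and all small $r$, then
\[
\limsup_{k\to\infty}\Ha^n_{d_k}(\varrho\inv(K))\le\Lambda'c\inv\Ha^n(K),\qquad K\subset X\text{ compact}.
\]
\item If $X$ is geodesic, then each $d_k$ is the distance of a smooth Riemannian metric.
\end{enumerate}
\end{theorem}

The lower bound assumed in (3) holds for all oriented LLC metric manifolds of finite volume \cite[Corollary 1.2]{BMW}. So for doubling spaces of dimension at least five, the approximation in \cite{MS} can be made with uniform doubling and LLC constants, and it can be made Riemannian whenever $X$ is geodesic. (Doubling is a stronger assumption than finite Nagata dimension.) We also obtain a description of all limit spaces.

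\begin{corollary}\label{cor:closure}
For $n\ge5$ and a compact metric space $X$, the following are equivalent.
\begin{enumerate}
\item For some $\Lambda,R$, the space $X$ is a Gromov--Hausdorff limit of closed, connected, $(\Lambda,R)$-regular Riemannian $n$-manifolds.
\item $X$ is geodesic, Ahlfors $n$-regular and LLC, and it is a cell-like image of a closed smooth $n$-manifold.
\end{enumerate}
\end{corollary}

The next consequence may be compared with the theorem of Bartels--L\"uck--Weinberger \cite{BLW} on hyperbolic groups with sphere boundary. Here no group action is assumed.

\begin{corollary}\label{cor:hyp}
Every doubling LLC metric $n$-sphere, $n\ge5$, is quasisymmetric to the boundary at infinity of a complete Gromov hyperbolic Riemannian metric on $\R^{n+1}$ with bounded curvature and positive injectivity radius.
\end{corollary}

\subsection{Outline}
Blow-ups of controlled manifolds need not be manifolds, so there are no uniform Euclidean charts to start from. In Section \ref{sec:blowup} we show that blow-ups are nevertheless cell-like images of manifolds. After multiplying by a Euclidean space we close up large balls to spheres, and apply a theorem of Grove--Petersen--Wu \cite{GPW}.

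\medskip In Section \ref{sec:stability} we prove a local and relative stability theorem over such a blow-up. The method, multiplication by a torus followed by the thin $h$-cobordism theorem, comes from \cite{Q1,GPW}. With smoothing theory it gives two statements about sequences of smooth embeddings whose constants are uniform over all controlled manifolds.

\medskip Section \ref{sec:atlas} is the core of the proof. We construct an atlas on the disjoint union of \emph{all} controlled manifolds in which only finitely many chart domains and finitely many transition maps occur. The domains need not be Euclidean balls. We also show that two such atlases become compatible after a small diffeomorphism. The use of finiteness to obtain uniform bounds is inspired by Cheeger--Kister \cite{CK} and Tukia--V\"ais\"al\"a \cite{TV}. The constants obtained in this way are not explicit.

\medskip The disjoint union contains every magnification of $X$. Hence one Riemannian metric on it gives all the metrics $g_r$; this is carried out in Section \ref{sec:metrics}. Theorem \ref{thm:approx} is proved in Section \ref{sec:approx}.

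\section{Preliminaries}\label{sec:prelim}

\subsection{Metric notions}
For a pseudometric $d$, we denote open balls by $B(x,r)$, open neighborhoods by $N_r(A)$, and the uniform distance of two maps by $d(f,g)$. A map $e$ is \emph{$\eps$-small} if $d(e(u),u)\le\eps$ on its domain. The notation $U\Subset V$ means that $\overline U$ is a compact subset of $V$. Embeddings between manifolds of equal dimension are injective continuous maps; they are open by invariance of domain. The next lemma is standard, cf.\ \cite[Section 7]{BMW}.

\begin{lemma}\label{lem:retract}
Let $X\subset\ell^\infty$ be compact and $(\Lambda,R)$-controlled. There are $C=C(\Lambda)$ and a continuous map $P\colon N_{R/C}(X)\to X$ with $\|P(w)-w\|\le C\dist(w,X)$.
\end{lemma}

\begin{proof}
For each integer $k$ and each $z$ in a maximal $2^{-k}$-separated subset of $X$, consider the set of $w\in N_{R/C}(X)$ with $2^{-k-1}<\dist(w,X)<2^{-k+1}$ and $\|w-z\|<2^{-k+2}$. These sets cover $N_{R/C}(X)\setminus X$ with multiplicity bounded in terms of $\Lambda$. Map the vertex $(k,z)$ of the nerve to $z$. Extend over the skeleta by local contractibility, so that simplices at this vertex have images of diameter $\lesssim2^{-k}$. Compose with a canonical map to the nerve, and put $P=\id$ on $X$.
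\end{proof}

\subsection{Cell-like maps and resolutions}
An \emph{ENR} is a locally compact, separable, finite-dimensional, locally contractible metric space. Compact controlled spaces are ENRs. A proper surjection is \emph{cell-like} if each fiber is contractible in each of its neighborhoods. A \emph{resolution} of dimension $n$ is a cell-like map $p\colon Z\to Y$ from a topological $n$-manifold onto an ENR. We write $Z_U=p\inv(U)$.

A map $q\colon Z\to Y$ is a \emph{$\delta$-equivalence over} an open set $U\subset Y$ if there are a map $\sigma\colon U\to Z$ and homotopies from $q\sigma$ and from $\sigma q|_{q\inv(U)}$ to the inclusions, whose tracks have diameter less than $\delta$ when measured in $Y$.

We use the following facts \cite{L,D}. A resolution $p$ restricts to a homotopy equivalence $Z_U\to U$ for every open $U$, and it is a $\delta$-equivalence for every $\delta>0$. Maps of finite complexes into $Y$ lift to $Z$ up to an arbitrarily small error, extending a given lift on a subcomplex. A uniform limit of resolutions $M\to X$ is a resolution.

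\begin{theorem}\label{thm:res}
Let $n\ge5$.
\begin{enumerate}
\item \textup{(Grove--Petersen--Wu \cite{GPW})} Let $S_i$ be closed topological $n$-manifolds with compatible metrics, such that for fixed $L,s_0$ each ball $B(a,s)\subset S_i$ with $s\le s_0$ is contractible in $B(a,Ls)$. If the $S_i$ converge in the Gromov--Hausdorff sense to a finite-dimensional compact space, then this space is an ENR with a resolution of dimension $n$.
\item \textup{(Quinn \cite[Section 3.2]{Q1}, \cite{Q2})} If $Y\times\R^k$ has a resolution of dimension $n+k$, then $Y$ has a resolution of dimension $n$.
\item \textup{(Edwards, Daverman; see \cite[Sections 24 and 26]{D})} If $p\colon Z\to Y$ is a resolution of dimension $n$, then $p\times\id\colon Z\times S^1\times S^1\to Y\times S^1\times S^1$ is a uniform limit of homeomorphisms.
\end{enumerate}
\end{theorem}

\subsection{Controlled topology}

\begin{theorem}[Edwards--Kirby {\cite[Theorem 5.1]{EK}}]\label{thm:EK}
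Let $K$ be a compact subset of an open set $U$ in a topological manifold $Y$. If embeddings $e_i\colon U\to Y$ converge uniformly to the inclusion, then for large $i$ they agree on $K$ with homeomorphisms of $Y$ that converge uniformly to the identity.
\end{theorem}

\begin{theorem}[Chapman--Ferry \cite{CF}]\label{thm:CF}
For $n\ge5$ and $\eps>0$ there is $\delta>0$ with the following property. If $q\colon V\to\R^n$ is a proper map from an $n$-manifold and a $\delta$-equivalence over $B(0,4)$, then there is an embedding $h\colon B(0,1)\to V$ such that $qh$ is $\eps$-small.
\end{theorem}

This is the local form of the $\alpha$-approximation theorem. The Handle Lemma of \cite{CF}, for a handle of index zero, replaces $q$ by a fine equivalence of $\R^n$ which is the identity near infinity and agrees with $q$ over $B(0,2)$ up to a homeomorphism of the domains. The global theorem for $S^n$ then gives $h$.

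\medskip Let $\Omega$ be a topological manifold with boundary $\partial_0\Omega\sqcup\partial_1\Omega$, let $\kappa\colon\Omega\to Y$ be proper, and let $U\subset Y$ be open. All sizes are measured in $Y$.
\begin{itemize}
\item $\Omega$ is a \emph{$(\delta,h)$-cobordism over $U$} if, for $j=0,1$, the set $\kappa\inv(U)$ deforms in $\Omega$ into $\partial_j\Omega$, relative to $\partial_j\Omega$, with tracks of size less than $\delta$.
\item $\Omega$ is \emph{$(\delta,1)$-connected over $U$} if every map of a finite $2$-complex into $U$ lifts to $\Omega$ up to an error $\delta$, extending any given lift on a subcomplex.
\item A \emph{$\delta$-product structure over $U$} is an open embedding $\Theta$ of $(\partial_0\Omega\cap\kappa\inv(U))\times[0,1]$ into $\Omega$, with $\Theta(a,0)=a$, $\Theta(a,1)\in\partial_1\Omega$ and tracks of size less than $\delta$, whose image contains $\kappa\inv(y)$ whenever $B(y,\delta)\subset U$.
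\end{itemize}

\begin{theorem}[Quinn {\cite[Theorem 2.7]{Q1}}]\label{thm:thin}
Let $Y$ be an ENR, let $U'\Subset U\Subset Y$ and $V'\Subset V\subset U$ be open, and let $n\ge5$ and $\eps>0$. There is $\delta>0$ with the following property. Suppose that $\Omega$ has dimension $n+1$, is a $(\delta,1)$-connected $(\delta,h)$-cobordism over $U$, and has a $\delta$-product structure over $V$. Then $\Omega$ has an $\eps$-product structure over $U'$ which agrees with the given one over $U'\cap V'$.
\end{theorem}

\subsection{Smooth structures}

\begin{theorem}[Kirby--Siebenmann \cite{KS}]\label{thm:KS}
Let $Q$ be a compact smooth $n$-manifold, $n\ge5$, possibly with boundary. Let $Q_0\subset\inte Q$ be a compact smooth $n$-dimensional submanifold, possibly empty. The smooth structures on the topological manifold $\inte Q$ that agree with the given one near $Q_0$ fall into finitely many classes, such that two structures in one class are related by diffeomorphisms that fix $Q_0$ pointwise and are arbitrarily $C^0$-close to the identity.
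\end{theorem}

The classes are the concordance classes relative to $Q_0$. They correspond to relative homotopy classes of maps into $\mathrm{TOP}/\mathrm O$ \cite[Essay IV, Theorem 10.1]{KS}, and this space has finite homotopy groups \cite[Essay V, Section 5]{KS}, \cite{KM}. The last assertion is \cite[Essay I, Theorem 4.1]{KS}.

\section{Resolutions of blow-ups}\label{sec:blowup}

From now on $n\ge5$ and $\Lambda\ge2$ are fixed, and all constants may depend on them. For $T\ge100\Lambda$, let $\cM_T$ be the class of pairs $(M,d)$ in which $d$ is the pullback of the metric of a $(\Lambda,T)$-controlled space $X$ under a cell-like map $\pi\colon M\to X$. Thus $d$ is a continuous pseudometric. Since $\pi$ is a homotopy equivalence over open sets, each $d$-ball $B(x,r)\subset M$ with $r\le T$ is contractible in $B(x,\Lambda r)$. The class $\cM_T$ decreases as $T$ increases, and it is invariant under replacing $d$ by $2d$.

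Consider $(M_i,d_i)\in\cM_{T_i}$ with $T_i\to\infty$, and points $x_i\in M_i$. By Gromov's compactness theorem we may pass to a subsequence and regard the spaces $X_i$ as subsets of $\ell^\infty$, with $\pi_i(x_i)=0$, that converge on bounded sets in the Hausdorff sense to a closed doubling set $Y\subset\ell^\infty$. We call $Y$ a \emph{blow-up}.

\begin{proposition}\label{prop:resolvable}
Every blow-up $Y$ is an ENR with a resolution of dimension $n$.
\end{proposition}

\begin{proof}
Put $k=n+2$ and $E_i=M_i\times\R^k$. For $a,b\in E_i$ we write $|a|$ and $|a-b|$ for the maximum norms computed from the images in $\ell^\infty\times\R^k$. Balls of radius $s\le T_i$ in $E_i$ are contractible in the concentric balls of radius $\Lambda s$.

We claim that for $0<t\le T_i/2$ there is a smooth closed $(n+k)$-disc $D_i(t)\subset E_i$ with
\begin{equation}\label{eq:disc}
\{|a|\le t\}\subset\inte D_i(t),\qquad D_i(t)\subset O:=\{|a|<2\Lambda t\}.
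\end{equation}
Choose a compact smooth $n$-dimensional submanifold $Q\subset B(x_i,2t)$ containing $\{d_i(\cdot,x_i)\le t\}$. The inclusion of $Q\times\{0\}$ in $O$ is null-homotopic and $\dim O=2n+2$. By general position it is isotopic to an embedding into a small disc. By isotopy extension, $Q\times\{0\}$ lies in the interior of a smooth closed disc in $O$. This interior contains $Q\times[-\eta,\eta]^k$ for some $\eta>0$. Applying a diffeomorphism of $(-2\Lambda t,2\Lambda t)^k$ that stretches $[-\eta,\eta]^k$ over $[-t,t]^k$ gives \eqref{eq:disc}.

Let $t_i=T_i/2$, and let $S_i$ be the one-point compactification of $\inte D_i(t_i)$, which is a sphere. Put
\[
h(a)=\frac1{1+|a|},\qquad\delta_i=\frac1{1+t_i},\qquad h_i=\max\{h-\delta_i,0\},\qquad h_i(\infty)=0.
\]
The function $h_i$ is $1$-Lipschitz and has compact support in $\inte D_i(t_i)$. Hence
\[
\hat d_i(a,b)=\min\{|a-b|,\,h_i(a)+h_i(b)\},\qquad\hat d_i(a,\infty)=h_i(a),
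\]
is a continuous pseudometric on $S_i$, for which $h_i$ is again $1$-Lipschitz. The same formulas with $h$ in place of $h_i$ define a metric on the one-point compactification $\hat Y$ of $Y\times\R^k$. Points with $|a|\ge t$ lie within $1/t$ of $\infty$, so $(S_i,\hat d_i)\to\hat Y$ in the Gromov--Hausdorff sense. As $Y$ is doubling, $\hat Y$ has finite dimension.

Let $\delta_i\le s\le1/(6\Lambda)$, and let $B$ be the $\hat d_i$-ball of radius $s$ about a point $a$. We show that $B$ is contractible in the concentric ball of radius $13\Lambda^2s$. If $h_i(a)\ge\Lambda s$, then the $\hat d_i$-balls of radii $s$ and $\Lambda s$ about $a$ are the corresponding balls of $E_i$, and we are done. Otherwise every $b\in B\setminus\{\infty\}$ has $h(b)<3\Lambda s$, so that $|b|>2\Lambda t$ with $t=1/(12\Lambda^2s)$. Note that $2\Lambda t\le t_i$. By \eqref{eq:disc}, $B$ lies in the open disc $S_i\setminus D_i(t)$. On this disc $h_i\le1/t$, so it lies in the ball of radius $13\Lambda^2s$ about $a$.

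It remains to correct the scales below $\delta_i$. Let $d_0$ be a round metric on $S_i$. Choose a concave homeomorphism $\omega$ of $[0,\infty)$ with $\hat d_i\le\omega\circ d_0$ and $\omega(1)\ge\delta_i$. The metric $\max\{\hat d_i,\min\{\omega\circ d_0,\delta_i\}\}$ induces the topology of $S_i$ and differs from $\hat d_i$ by at most $\delta_i$. Its balls of radius at most $\delta_i$ are spherical caps, and its larger balls are $\hat d_i$-balls. By Theorem \ref{thm:res}(1), $\hat Y$ is an ENR with a resolution of dimension $n+k$. The same then holds for its open subset $Y\times\R^k$, and Theorem \ref{thm:res}(2) completes the proof.
\end{proof}

\begin{definition}
An \emph{approximate resolution} of an ENR $Y$ is a sequence of maps $q_i\colon M_i'\to Y$ from manifolds of a fixed dimension such that, for each open $U\Subset Y$ and each $\delta>0$, all but finitely many $q_i$ are proper over $U$ and are $\delta$-equivalences over $U$.
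\end{definition}

\begin{lemma}\label{lem:approxres}
For a blow-up $Y$ there are $s_i\to\infty$ and an approximate resolution $q_i\colon B(x_i,s_i)\to Y$ with $\sup\|q_i-\pi_i\|\to0$.
\end{lemma}

\begin{proof}
Let $P$ be a retraction of a neighborhood of $Y$ in $\ell^\infty$ onto $Y$. If $s_i\to\infty$ slowly enough, then $q_i=P\pi_i$ is defined on $B(x_i,s_i)$ and $\sup\|q_i-\pi_i\|\to0$. In particular, $q_i$ is eventually proper over any given bounded open set $U$. Let $P_i$ be the retraction onto $X_i$ from Lemma \ref{lem:retract}, and let $\sigma_i$ be an inverse of the $(1/i)$-equivalence $\pi_i$. We use $\sigma_iP_i$ as an inverse of $q_i$ over $U$. The map $q_i\sigma_iP_i$ is close to the inclusion of $U$, and $P_iq_i$ is close to $\pi_i$. Straight line homotopies, followed by $P$ and $P_i$ respectively, give small homotopies between these maps. The second one yields $\sigma_iP_iq_i\simeq\sigma_i\pi_i\simeq\id$ with small tracks.
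\end{proof}

\section{Local stability}\label{sec:stability}

\subsection{Stability of resolutions}
Let $p\colon Z\to Y$ be a resolution and $q_i\colon M_i'\to Y$ an approximate resolution of the same dimension. A sequence of embeddings $h_i\colon Z_U\to M_i'$, defined for large $i$, is \emph{adapted over} the open set $U$ if $q_ih_i\to p$ uniformly on $Z_U$.

\begin{lemma}\label{lem:onto}
If $(h_i)$ is adapted over $U$ and $K\subset U$ is compact, then $q_i\inv(K)\subset h_i(Z_U)$ for large $i$.
\end{lemma}

\begin{proof}
Choose an open set $U'$ with $K\subset U'\Subset U$. Given $w\in q_i\inv(K)$, pick $u\in Z$ with $p(u)=q_i(w)$. The $q_i$ are arbitrarily fine equivalences over $U'$, and $Y$ is locally path connected. Hence $h_i(u)$ and $w$ are joined by a path whose image in $Y$ has diameter tending to zero, uniformly in $w$. For large $i$ this path avoids $h_i(p\inv(\partial U'))$, which contains the frontier of $h_i(Z_{U'})$.
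\end{proof}

\begin{proposition}\label{prop:stable}
Suppose that the dimension is at least five. Let $(e_i)$ be adapted over an open set $V$, possibly empty, and let $U\Subset Y$ and $V'\Subset V$ be open. Then there is a sequence $(h_i)$ adapted over $U\cup V'$ with $h_i=e_i$ on $Z_{V'}$.
\end{proposition}

\begin{proof}
Call $p$ \emph{stable} if the assertion holds for all choices of the other data. By Theorem \ref{thm:res}(3), the proposition follows from the three steps below, the last one being applied twice.

\medskip\emph{Step 1: the identity of a manifold $Y$ is stable.} By Theorem \ref{thm:CF}, every point has a neighborhood over which there is an adapted sequence. By induction it suffices to prove the following. If $(h_i^1)$ and $(h_i^2)$ are adapted over $U_1$ and $U_2$, and $U_j'\Subset U_j$, then some adapted sequence over $U_1'\cup U_2'$ agrees with $h_i^1$ on $U_1'$.

Choose $U_j'\Subset U_j''\Subset U_j$. By Lemma \ref{lem:onto}, the maps $(h_i^2)\inv h_i^1$ are eventually defined on a fixed neighborhood of $K=\overline{U_1''}\cap\overline{U_2''}$, and they converge to the inclusion. By Theorem \ref{thm:EK} they agree on $K$ with homeomorphisms $\gamma_i\to\id$. Put $h_i=h_i^1$ on $U_1'$ and $h_i=h_i^2\gamma_i$ on $U_2'$. If $i$ is large and $h_i(u)=h_i(v)$ with $u\in U_1'$ and $v\in U_2'$, then $u$ and $v$ are so close that both lie in $K$. Hence $u=v$, and $h_i$ is an embedding.

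\medskip\emph{Step 2: if $p$ is a uniform limit of homeomorphisms $\theta_i$, then $p$ is stable.} Apply Step 1 to the embeddings $e_i\theta_i\inv$, with $V$ slightly shrunk and $U,V'$ slightly enlarged, and compose the result with $\theta_i$.

\medskip\emph{Step 3: if $p\times\id_{S^1}$ is stable, then so is $p$.} Choose open sets $V'\Subset V_1\Subset V_2\Subset V$ and $U\cup V_2\Subset U_1\Subset U_2\Subset U_3\Subset Y$. By assumption there are embeddings $Z_{U_3}\times S^1\to M_i'\times S^1$, adapted for $q_i\times\id$, that equal $e_i\times\id$ on $Z_{V_2}\times S^1$. Their circle components converge to the projection. They therefore lift to embeddings
\[
H_i\colon Z_{U_3}\times\R\to M_i'\times\R
\]
whose real components converge uniformly to the projection, and $H_i=e_i\times\id$ on $Z_{V_2}\times\R$. By Lemma \ref{lem:onto}, $H_i\inv$ is eventually defined on $q_i\inv(U_2)\times\R$. Let $\tau_i$ be its real component, so that $|\tau_i(w,t)-t|\to0$ uniformly. Set
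\[
\Omega_i=\{(w,t):q_i(w)\in U_2,\ \tau_i(w,t)\ge0,\ t\le1\},\qquad\kappa_i(w,t)=q_i(w).
\]
Then $\Omega_i$ is a manifold with boundary parts $\partial_0\Omega_i=\{\tau_i=0\}$ and $\partial_1\Omega_i=\{t=1\}$, and $\kappa_i\colon\Omega_i\to U_2$ is proper.

We check the hypotheses of Theorem \ref{thm:thin} over $U_1$. To deform into $\partial_0\Omega_i$, slide along the lines $H_i(\{u\}\times\R)$ to $\tau_i=0$, and compose this homotopy with $(w,t)\mapsto(w,\min\{t,1\})$. To deform into $\partial_1\Omega_i$, slide along the lines $\{w\}\times\R$ to $t=1$, and compose with $H_i(u,t)\mapsto H_i(u,\max\{t,0\})$. Both kinds of lines have images in $Y$ of diameter tending to zero. Thus $\Omega_i$ is a $(\delta_i,h)$-cobordism over a neighborhood of $\overline{U_1}$, with $\delta_i\to0$. Next, $H_i(\cdot,0)$ identifies an open subset of $Z$ with $\partial_0\Omega_i$, and under this identification $\kappa_i$ converges to $p$. The first deformation and the lifting property of $p$ therefore show that $\Omega_i$ is $(\delta_i',1)$-connected over $U_1$, with $\delta_i'\to0$. Finally, $q_i\inv(V_1)\subset e_i(Z_{V_2})$ by Lemma \ref{lem:onto}, so the part of $\Omega_i$ over $V_1$ is exactly $q_i\inv(V_1)\times[0,1]$.

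Theorem \ref{thm:thin} gives $\eps_i$-product structures $\Theta_i$, with $\eps_i\to0$, over a fixed neighborhood of $\overline{U\cup V'}$. They agree with the obvious product structure over a fixed neighborhood of $\overline{V'}$. The embeddings defined by $\Theta_i(H_i(u,0),1)=(h_i(u),1)$ are as required.
\end{proof}

\subsection{Charts}
A \emph{model} is a ball $W=B(x',\rho)$, with its center and radius, in a closed smooth $n$-manifold carrying a continuous pseudometric $d'$. We put $W^{-s}=B(x',\rho-s)$.

\begin{definition}
An \emph{$\eps$-chart} of $(M,d)$ with center $z$ and radius $\rho$ is an embedding $H\colon W\to M$ of a model $W=B(x',\rho)$ such that $B(z,\rho-\eps)\subset H(W)$ and, for all $u,v\in W$,
\[
|d(H(u),H(v))-d'(u,v)|\le\eps,\qquad|d(H(u),z)-d'(u,x')|\le\eps.
\]
\end{definition}

The restriction $H^{-s}$ of $H$ to $W^{-s}$ is again an $\eps$-chart. Composing $H$ with a $\sigma$-small homeomorphism of $M$ gives an $(\eps+2\sigma)$-chart with the same center. Moreover,
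\begin{equation}\label{eq:margin}
N_\eta(H(W^{-s}))\subset H(W)\quad\text{whenever }\eta+2\eps\le s.
\end{equation}

\begin{lemma}\label{lem:charts}
For each $\eps\in(0,1)$ there is $T$ with the following property. Every sequence $(M_i,d_i,x_i)$ of pointed members of $\cM_T$ has a subsequence which, after relabeling, admits smooth $\eps$-charts $G_i\colon B(x_1,50)\to M_i$ with center $x_i$.
\end{lemma}

\begin{proof}
We claim that for some $T$ the following holds. If two pointed members $(M,d,x)$ and $(\tilde M,\tilde d,\tilde x)$ of $\cM_T$ have balls of radius $T$ that are $(1/T)$-close in the pointed Gromov--Hausdorff sense, then there is an $(\eps/4)$-chart $B(x,60)\to\tilde M$ with center $\tilde x$. Otherwise we get two sequences of counterexamples which, after passing to a subsequence, have a common blow-up $Y$. Let $p\colon Z\to Y$ be a resolution as in Proposition \ref{prop:resolvable}. Lemma \ref{lem:approxres} and Proposition \ref{prop:stable} give adapted sequences $h_i$ and $\tilde h_i$ over $B(0,70)$. By Lemma \ref{lem:onto}, the restriction of $\tilde h_ih_i\inv$ to $B(x_i,60)$ is an $(\eps/4)$-chart for large $i$, a contradiction.

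Balls of radius $T$ in members of $\cM_T$ are uniformly totally bounded. So after passing to a subsequence we have $(\eps/4)$-charts $F_i\colon B(x_1,60)\to M_i$ with center $x_i$. Choose a compact smooth $n$-dimensional submanifold $Q$ with $B(x_1,55)\subset Q\subset B(x_1,60)$. Pull back the smooth structures of the $M_i$ to $\inte Q$. By Theorem \ref{thm:KS} there is an index $i$ such that, for infinitely many $j>i$, some $(\eps/4)$-small homeomorphism $\beta_j$ of $\inte Q$ makes $F_j\beta_jF_i\inv$ a smooth embedding. Its restriction to $B(x_i,50)$ is an $\eps$-chart with center $x_j$.
\end{proof}

\subsection{Extension of small embeddings}
We will extend small embeddings to small homeomorphisms. Making the extension smooth meets an obstruction, but the obstruction lies in a finite set. This explains the form of the next statement.

\begin{lemma}\label{lem:extend}
For each $\eps\in(0,1)$ there are $\delta(\eps)\in(0,\eps)$ and $T$ with the following property. Let $(M,d)\in\cM_T$, let $V$ be a smooth $n$-manifold, and let $e_1,e_2,\ldots\colon V\to M$ be smooth embeddings with $d(e_i,e_1)\le\delta(\eps)$. Let $K\subset V$, $D\subset M$ and $A=e_1(K)$. Suppose that
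\begin{enumerate}
\item $\diam A\le50$ and $N_\eps(A)\subset e_1(V)$;
\item $e_i(u)=e_1(u)$ whenever $e_1(u)\in N_\eps(D)$.
\end{enumerate}
Then there is an infinite set $J$ such that, for all $i,j\in J$, some $3\eps$-small diffeomorphism $\gamma$ of $M$ satisfies $\gamma e_i=e_j$ on $K$ and is the identity on $D$ and outside $N_\eps(A)$.
\end{lemma}

\begin{proof}
We may assume $A\ne\varnothing$. Consider the open set
\[
E=N_{\eps/4}(A)\cup N_{\eps/4}(D)\cup\{\dist(\cdot,A)>3\eps/4\}.
\]
Let $e\colon N_\eps(A)\to M$ be a $\delta$-small embedding that fixes $N_\eps(A)\cap N_\eps(D)$ pointwise, where $\delta<\eps/10$. Define $\tilde e$ on $N_{\eps/10}(E)$ to be $e$ at the points of $N_{\eps/2}(A)$ and the identity elsewhere. Points of $N_{\eps/10}(E)$ whose distance from $A$ lies between $0.35\eps$ and $0.65\eps$ are fixed by $e$. Hence $\tilde e$ is an embedding. We claim that, if $\delta$ and $1/T$ are small in terms of $\eps$, then $\tilde e|_E$ extends to an $\eps$-small homeomorphism of $M$.

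Suppose not. Take counterexamples $M_m,A_m,E_m,\tilde e_m$ with $\delta_m\to0$ and $T_m\to\infty$, and base points $x_m\in A_m$. After passing to a subsequence we have a blow-up $Y$, a resolution $p\colon Z\to Y$, and an adapted sequence $(h_m)$ over $U=B(0,200)$. We may also assume that the sets $\pi_m(E_m\cap B(x_m,100))$ converge to a compact set $L\subset Y$. Let $O$ and $O'$ be the neighborhoods of $L$ in $Y$ of radii $\eps/20$ and $\eps/40$. For large $m$,
\[
h_m(Z_O)\subset N_{\eps/10}(E_m),\qquad E_m\cap B(x_m,100)\subset h_m(Z_{O'}).
\]
The sequence $(\tilde e_mh_m)$ is adapted over $O$. By Proposition \ref{prop:stable}, it agrees on $Z_{O'}$ with a sequence $(h_m')$ adapted over $U$. The embeddings $h_m'h_m\inv$ of $B(x_m,100)$ are $o(1)$-small and agree with $\tilde e_m$ on $E_m\cap B(x_m,100)$. In particular, they are the identity outside $B(x_m,60)$. Extended by the identity, they become embeddings of the closed connected manifolds $M_m$ into themselves, hence homeomorphisms. This contradiction proves the claim.

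Apply the claim to $e=e_ie_1\inv$ and call the resulting homeomorphism $\gamma_i$. It restricts to a smooth embedding of $E$. Choose a compact smooth $n$-dimensional submanifold $Q_0\subset E$ containing $A\cup D\cup(M\setminus N_\eps(A))$. The pullbacks of the smooth structure of $M$ under the $\gamma_i$ agree with the given structure on $E$. By Theorem \ref{thm:KS} there is an infinite set $J$ such that, for $i,j\in J$, some $\eps$-small homeomorphism $\beta$ fixing $Q_0$ pointwise makes $\gamma=\gamma_j\beta\gamma_i\inv$ a diffeomorphism. On $K$ we have $\gamma e_i=\gamma_j\beta e_1=e_j$, and the other properties are immediate.
\end{proof}

\section{Atlases of finite type}\label{sec:atlas}

Fix one manifold $M$ in each diffeomorphism class, so that $\cM_T$ is a set. Let $\bM_T$ be the disjoint union of all members of $\cM_T$, with $d=\infty$ between different components.

\begin{definition}
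A \emph{system of $\delta$-charts} is an indexed family $\cA$ of smooth $\delta$-charts in $\bM_T$, with radii in $[1/2,3]$, such that the number of centers in a ball of radius $20$ is bounded. It has \emph{finite type} if only finitely many models, and only finitely many transition maps $H'^{-1}\circ H$ with $H,H'\in\cA$, occur.
\end{definition}

A system need not cover $\bM_T$. We write $\cA^{-s}$ for the family of restrictions $H^{-s}$, and $\Phi\cA$ for the family of compositions with a diffeomorphism $\Phi$. Both operations preserve finite type. The union of two systems of finite type is usually not of finite type, and the following lemma is the basic step in correcting this.

\begin{lemma}\label{lem:step}
For each $\eps\in(0,1/10]$ there are $\delta>0$ and $T_0$ such that the following holds for $T\ge T_0$. Let $\cA,\cB,\cS$ be systems of $\delta$-charts in $\bM_T$ with radii at least $3/4$. Suppose that $\cA\cup\cB$ and $\cB\cup\cS$ have finite type, and that the centers of $\cS$ are $20$-separated. Then there is an $\eps$-small diffeomorphism $\Phi$ of $\bM_T$ which fixes the images of the charts in $\cB^{-\eps}$ pointwise, and for which $(\cA\cup\cB\cup\Phi\cS)^{-\eps}$ has finite type.
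\end{lemma}

\begin{proof}
With the function $\delta(\cdot)$ of Lemma \ref{lem:extend}, put
\[
\eta=\eps/10,\qquad\sigma=\delta(\eta)/20,\qquad\delta=\delta(\sigma)/7.
\]
Take $T_0$ so large that Lemma \ref{lem:extend} holds for $\eta$ and $\sigma$, and Lemma \ref{lem:charts} holds for $\delta$.

Let $H_z\in\cS$ be the chart with center $z$. The \emph{neighbors} of $z$ are the charts of $\cA\cup\cB$ with center in $B(z,10)$. The images of the other charts of $\cA\cup\cB$ miss $B(z,5)$. We say that a center $z'$ \emph{follows} $z$ if there is an $\eps$-small diffeomorphism $\Phi_{z'}$, supported in $B(z',5)$ and fixing the images of $\cB^{-\eps}$ pointwise, with this property: every nonempty transition map between $\Phi_{z'}H_{z'}^{-\eps}$ and a chart of $(\cA\cup\cB)^{-\eps}$ also occurs between $H_z^{-\eps}$ and a chart of $(\cA\cup\cB)^{-\eps}$.

It suffices to show that in every sequence $z_1,z_2,\ldots$ of centers of $\cS$, some term follows an earlier one. Indeed, there is then a finite set of centers such that every center $z'$ follows one of them, since otherwise we could choose a sequence without this property inductively. The corresponding maps $\Phi_{z'}$ have disjoint supports and combine to the required diffeomorphism.

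Given such a sequence, we pass to subsequences repeatedly and relabel each time. Write $H_i=H_{z_i}$, and list the neighbors of $z_i$ as $F_{i,1},\dots,F_{i,l}$. By the finite type hypotheses we may assume that the following do not depend on $i$:
\begin{itemize}
\item the number $l$, and the set $I$ of indices $a$ with $F_{i,a}\in\cB$;
\item the models $W$ of $H_i$ and $W_a$ of $F_{i,a}$;
\item the maps $F_{i,b}\inv F_{i,a}$ for all $a,b$, and the maps $F_{i,a}\inv H_i$ for $a\in I$.
\end{itemize}

\medskip\emph{Step 1: transfer to one manifold.} By Lemma \ref{lem:charts} we may assume that there are $(M,d)\in\cM_T$, $x\in M$, and smooth $\delta$-charts $G_i\colon B(x,50)\to\bM_T$ with center $z_i$. The maps $G_i\inv F_{i,a}$ and $G_i\inv H_i$ are $2\delta$-charts in $M$. Choose a finite $\delta$-dense set in each model. Since $M$ is compact, we may assume that the image of each of these points varies by at most $\delta$ with $i$. Then, for all $i,j,a$,
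\begin{equation}\label{eq:close}
d(G_i\inv F_{i,a},G_j\inv F_{j,a})\le7\delta,\qquad d(G_i\inv H_i,G_j\inv H_j)\le7\delta.
\end{equation}

\medskip\emph{Step 2: align the neighbors.} Glue the $W_a$ along the maps $F_{i,b}\inv F_{i,a}$ to a smooth manifold $V$, which does not depend on $i$. The maps $G_i\inv F_{i,a}$ combine to smooth embeddings $e_i\colon V\to M$. Let $K\subset V$ be the union of the sets $W_a^{-\eps/2}$. By \eqref{eq:margin} and \eqref{eq:close}, Lemma \ref{lem:extend} applies with parameter $\sigma$ and $D=\varnothing$. We obtain a subsequence and $3\sigma$-small diffeomorphisms $\beta_i$ of $M$ such that
\[
F_a:=\beta_iG_i\inv F_{i,a}\colon W_a^{-\eps/2}\to M
\]
does not depend on $i$. Put $H_i'=\beta_iG_i\inv H_i$. The maps $F_a$ and $H_i'$ are $7\sigma$-charts, and $d(H_i',H_j')\le7\sigma\le\delta(\eta)$.

\medskip\emph{Step 3: align the new charts.} Let $D=\bigcup_{a\in I}F_a(W_a^{-\eps})$. Suppose that $H_1'(u)\in N_\eta(D)$. Since $\eta+14\sigma\le\eps/2$, \eqref{eq:margin} gives $H_1'(u)=F_a(v)$ for some $a\in I$ and $v\in W_a^{-\eps/2}$. This says that $H_1(u)=F_{1,a}(v)$. As $a\in I$, it follows that $H_i(u)=F_{i,a}(v)$ for every $i$, and so $H_i'(u)=F_a(v)=H_1'(u)$.

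Thus Lemma \ref{lem:extend} applies with parameter $\eta$ to the embeddings $H_i'$ and the sets $W^{-\eps}$ and $D$. It gives $i<j$ and a $3\eta$-small diffeomorphism $\gamma$, supported in $B(x,4)$ and fixing $D$ pointwise, such that $\gamma H_j'=H_i'$ on $W^{-\eps}$. Define
\[
\Phi_{z_j}=G_j\beta_j\inv\gamma\beta_jG_j\inv,
\]
extended by the identity. This map is supported in $B(z_j,5)$, moves points by at most $3\eta+6\sigma+\delta\le\eps$, and fixes the images of $\cB^{-\eps}$ pointwise. For $u\in W^{-\eps}$ and $v\in W_a^{-\eps}$ we have
\[
\Phi_{z_j}H_j(u)=F_{j,a}(v)\iff H_i'(u)=F_a(v)\iff H_i(u)=F_{i,a}(v).
\]
Hence $z_j$ follows $z_i$.
\end{proof}

\begin{proposition}\label{prop:atlas}
For each $\eps\in(0,1/10]$ there are $\delta_0\in(0,\eps)$ and $T_0$ such that the following hold in $\bM_T$ for $T\ge T_0$.
\begin{enumerate}
\item There is a finite type system of $\eps$-charts of radius $2$ whose centers form a maximal $1$-separated set.
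\item Let $\cA$ and $\cA'$ be finite type systems of $\delta_0$-charts with radii at least $1$, and suppose that the centers of $\cA'$ are $(1/2)$-separated. Then $(\cA\cup\Phi\cA')^{-\eps}$ has finite type for some $\eps$-small diffeomorphism $\Phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
By the doubling condition there is $m=m(\Lambda)$ such that every $(1/2)$-separated set splits into $m$ sets that are $20$-separated. Choose positive numbers $\eps_m,\eps_{m-1},\dots,\eps_1,\delta_0$, in this order, each much smaller than the one before. With $s_l=\eps_1+\dots+\eps_l$, we require that $s_m,\delta_0\le\eps/3$, and that $\delta_0+2s_{l-1}$ is at most the constant $\delta$ which Lemma \ref{lem:step} assigns to $\eps_l$. Take $T_0$ large enough for these $m$ uses of Lemma \ref{lem:step}, and for Lemma \ref{lem:charts} with parameter $\delta_0$.

(1) Fix a maximal $1$-separated set. By Lemma \ref{lem:charts}, every sequence in it has terms $z_i,z_j$, $i<j$, for which there is a smooth $\delta_0$-chart with model $B(z_i,3)$ and center $z_j$. As in the previous proof, finitely many models therefore suffice to give every point of the set a smooth $\delta_0$-chart of radius $3$. Split these charts into systems $\cS_1,\dots,\cS_m$ with $20$-separated centers. Each $\cS_l$ has finite type, because its charts have disjoint images.

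Start with $\cA_0=\varnothing$. Given a finite type system $\cA_{l-1}$ of $(\delta_0+2s_{l-1})$-charts, apply Lemma \ref{lem:step} with parameter $\eps_l$ to the triple $\cA_{l-1},\varnothing,\cS_l$. We get the finite type system $\cA_l=(\cA_{l-1}\cup\Phi\cS_l)^{-\eps_l}$ of $(\delta_0+2s_l)$-charts. Finally, restrict the charts of $\cA_m$ to radius $2$.

(2) Split $\cA'$ into systems $\cS_1,\dots,\cS_m$ with $20$-separated centers, and put $\cB_l=\cS_1\cup\dots\cup\cS_l$. We construct $s_l$-small diffeomorphisms $\Phi_l$ such that $(\cA\cup\Phi_l\cB_l)^{-s_l}$ has finite type, starting with $\Phi_0=\id$. Given $\Phi_{l-1}$, consider the triple
\[
\cA^{-s_{l-1}},\qquad(\Phi_{l-1}\cB_{l-1})^{-s_{l-1}},\qquad(\Phi_{l-1}\cS_l)^{-s_{l-1}}.
\]
The union of the first two systems has finite type by induction. The union of the last two has finite type because $\cA'$ does. Lemma \ref{lem:step} with parameter $\eps_l$ gives a diffeomorphism $\Phi$ that does not change the charts of $(\Phi_{l-1}\cB_{l-1})^{-s_l}$. Hence $\Phi_l=\Phi\Phi_{l-1}$ has the required property, and $\Phi_m$ proves (2).
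\end{proof}

\section{Construction of the Riemannian metrics}\label{sec:metrics}

Let $\delta_0$ be given by Proposition \ref{prop:atlas} for $\eps=1/10$. Fix $T=T(n,\Lambda)$ so large that the proposition holds both for $\eps=1/10$ and for $\eps=\delta_0$. Let $\cA$ be a finite type system of $\delta_0$-charts as in part (1).

For each of its finitely many models $W=B(x',2)$, choose a Riemannian metric $g_W$ on $W$ and a smooth function $\chi_W\ge0$. We require $\chi_W$ to have compact support in $B(x',1.7)$ and to be positive on the compact set $K_W=\{d'(\cdot,x')\le1.2\}$. The sets $H(K_W)$, $H\in\cA$, cover $\bM_T$. Hence
\[
g^0=\sum_{H\in\cA}H_*(\chi_Wg_W)
\]
is a smooth Riemannian metric on $\bM_T$.

We now compare two consecutive scales. On a component $(M,d)$ of $\bM_T$, let $\cA'$ and $g'$ be the charts and the metric that $\cA$ and $g^0$ give on the component $(M,2d)$. After the pseudometrics of the models are halved, $\cA'$ is a finite type system of $\delta_0$-charts of radius $1$ with $(1/2)$-separated centers. By Proposition \ref{prop:atlas}(2) there is a $(1/10)$-small diffeomorphism $\Phi$ such that $(\cA\cup\Phi\cA')^{-1/10}$ has finite type. Put
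\[
g^1=\tfrac14\Phi_*g',\qquad g^\tau=(1-\tau)g^0+\tau g^1,\quad0\le\tau\le1.
\]

\begin{lemma}\label{lem:unit}
There are $c,C>0$, depending only on $n$ and $\Lambda$, such that for all $\tau\in[0,1]$ and $u,v\in\bM_T$:
\begin{enumerate}
\item $|\sec(g^\tau)|\le C$, $\inj(g^\tau)\ge c$, and $C\inv g^0\le g^\tau\le Cg^0$;
\item if $d(u,v)<2$, then $d_{g^\tau}(u,v)\le C$;
\item if $d_{g^\tau}(u,v)<c$, then $d(u,v)\le4$.
\end{enumerate}
\end{lemma}

\begin{proof}
All summands of $g^0$ and $g^1$ are supported in the images of the corresponding charts of $(\cA\cup\Phi\cA')^{-1/10}$. For $H\in\cA$, the tensors $H^*g^0$ and $H^*g^1$ on $W^{-1/10}$ are thus sums of boundedly many terms from a finite list. So only finitely many pairs $(H^*g^0,H^*g^1)$ occur on these sets.

By compactness of $K_W\times[0,1]$, this gives (1). It also gives $c>0$ such that each $g^\tau$-ball of radius $c$ centered in $H(K_W)$ lies in $H(W^{-1/10})$, which proves (3). For the same reason, each $H(K_W)$ is covered by boundedly many $g^\tau$-balls of radius $c$. By the doubling condition, so is each $d$-ball $B(u,2\Lambda)$. If $d(u,v)<2$, then $u$ and $v$ are joined by a path in this ball, and (2) follows.
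\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The statement is invariant under scaling, so we may assume $R=T$. We construct $g_r$ for $0<r\le1$. Denote the pullback of $d$ under $\varrho$ again by $d$. For each integer $k\ge0$, the pair $(M,2^kd)$ is a component of $\bM_T$. Let $g_k^\tau$ and $\Phi_k$ be the restrictions of $g^\tau$ and $\Phi$ to it. Then
\[
g_k^1=\tfrac14(\Phi_k)_*g_{k+1}^0,\qquad d(\Phi_k,\id)\le2^{-k}/10.
\]
Put $\Psi_0=\id$ and $\Psi_{k+1}=\Phi_k\inv\Psi_k$. The maps $\varrho\Psi_k$ converge uniformly to a map $f$, and
\begin{equation}\label{eq:f}
d(f,\varrho\Psi_k)\le2^{-k}/5.
\end{equation}
This proves (4).

Fix a smooth function $\tau\colon[1/2,1]\to[0,1]$ equal to $1$ near $1/2$ and to $0$ near $1$. Define
\[
g_r=4^{-k}\Psi_k^*g_k^{\tau(2^kr)},\qquad2^{-k-1}\le r\le2^{-k}.
\]
Since $4^{-k}\Psi_k^*g_k^1=4^{-k-1}\Psi_{k+1}^*g_{k+1}^0$, this is a smooth family. Property (1) follows from Lemma \ref{lem:unit}(1) by scaling. If $d(f(u),f(v))\le r$, then $2^kd(\Psi_k(u),\Psi_k(v))<2$ by \eqref{eq:f}, and Lemma \ref{lem:unit}(2) gives (2).

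To prove (3), subdivide a geodesic into boundedly many pieces and use Lemma \ref{lem:unit}(3) and \eqref{eq:f}. This shows that, for all $0<s\le1$,
\begin{equation}\label{eq:coarse}
d_{g_s}(u,v)\le s\quad\Longrightarrow\quad d(f(u),f(v))\le Cs.
\end{equation}
Integrating the bound on $\partial_rg_r$ gives $L=L(n,\Lambda)>0$ such that $d_{g_s}\le(r/s)^Ld_{g_r}$ for $s\le r$. Let $\alpha=1/(L+1)$. If $0<d_{g_r}(u,v)\le r$, put $s=r^{1-\alpha}d_{g_r}(u,v)^\alpha$. Then $s\le r$ and $d_{g_s}(u,v)\le(r/s)^Ld_{g_r}(u,v)=s$. Now \eqref{eq:coarse} gives (3).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:hyp}]
Take $M=S^n$ above, and give $M\times(0,1]$ the metric $G=r^{-2}(dr^2+g_r)$. In the coordinates $(u,t)\mapsto(\Psi_k\inv H(u),2^{-k}t)$ on $W^{-1/10}\times[1/2,1]$, the metric $G$ takes only finitely many forms. Moreover, $g_r$ is independent of $r$ near $r=2^{-k}$, uniformly on the scale $2^{-k}$. Attaching a disc along $M\times\{1\}$ therefore gives a complete metric on $\R^{n+1}$ with bounded curvature and positive injectivity radius.

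By \cite[Sections 7 and 8]{BS}, the space $X\times(0,\diam X]$ with the distance
\[
2\log\frac{d(x,y)+\max\{r,s\}}{\sqrt{rs}}
\]
between $(x,r)$ and $(y,s)$ is roughly geodesic and Gromov hyperbolic. Its boundary is $X$, and $d$ is a visual metric. The map $(u,r)\mapsto(f(u),r)$ has coarsely dense image. By Theorem \ref{thm:main}(1)--(3), two points are at bounded $G$-distance if and only if their images are at bounded distance, with uniform bounds. Both spaces are roughly geodesic, so the map is a quasi-isometry. Hence $G$ is Gromov hyperbolic, and the induced map of boundaries is quasisymmetric \cite[Section 6]{BS}.
\end{proof}

\section{Approximation with uniform constants}\label{sec:approx}

Let $f$ and $g_r$ be as in Theorem \ref{thm:main}, and embed $X\subset\ell^\infty$. In this section $r$ is small and $g=g_r$. The letter $C$ denotes constants that depend only on $n$ and $\Lambda$ and may change from line to line. Subdividing geodesics and using Theorem \ref{thm:main}(3), we get
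\begin{equation}\label{eq:upper}
d(f(u),f(v))\le Cd_g(u,v)+Cr,\qquad u,v\in M.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:approx}(1)--(3)]
By \eqref{eq:upper}, $f$ is $C$-Lipschitz on a maximal $r$-separated subset of $(M,g)$. Extend this restriction to a $C$-Lipschitz map $F\colon M\to\ell^\infty$. Then $\|F-f\|\le Cr$. The metric
\[
\rho(u,v)=\max\big\{\min\{d_g(u,v),r\},\ \|F(u)-F(v)\|\big\}
\]
satisfies, for some $C_0=C_0(n,\Lambda)$,
\begin{equation}\label{eq:rho}
\min\{d_g,r\}\le\rho\le C_0d_g,\qquad|\rho(u,v)-d(f(u),f(v))|\le C_0r.
\end{equation}
In particular, $\rho$ is bi-Lipschitz equivalent to $d_g$, and $\vol_g\le\Ha^n_\rho\le C_0^n\vol_g$. Moreover,
\begin{gather}
B_g(u,s/C_0)\subset B_\rho(u,s)\subset B_g(u,s),\qquad s\le r,\label{eq:small}\\
f\inv B(f(u),s-C_0r)\subset B_\rho(u,s)\subset f\inv B(f(u),s+C_0r),\qquad s>0.\label{eq:large}
\end{gather}

For $s\le r/C$, the $g$-balls of radius $s$ are uniformly bi-Lipschitz to Euclidean balls. By \eqref{eq:small}, $\rho$ has the required contractibility, doubling and volume bounds at these scales.

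Now let $r/C\le s\le R/C$. Since $f$ is a homotopy equivalence over open sets, \eqref{eq:large} shows that $B_\rho(u,s)$ is contractible in $B_\rho(u,Cs)$. For $s\ge10C_0r$, the doubling bound follows from \eqref{eq:large} and that of $X$. For smaller $s$, \eqref{eq:large} and Theorem \ref{thm:main}(2) show that $B_\rho(u,s)$ is covered by boundedly many $g$-balls of radius $Cr$. The doubling and volume bounds at these scales then follow from Theorem \ref{thm:main}(1).

To estimate larger volumes, let $\nu(A)$ be the largest cardinality of an $(r/2)$-separated subset of $A\subset X$. We have
\begin{equation}\label{eq:vol}
\vol_g(f\inv(A))\le Cr^n\nu(A),\qquad\vol_g(f\inv(N_{Cr}(A)))\ge C\inv r^n\nu(A).
\end{equation}
The first bound holds because the preimage of a ball of radius $r/2$ lies in a $g$-ball of radius $Cr$. For the second, take a $Cr$-separated subset of $A$ of cardinality comparable to $\nu(A)$, and choose one preimage of each of its points. By \eqref{eq:upper}, the $g$-balls of radius $r$ about these preimages are disjoint and lie in $f\inv(N_{Cr}(A))$.

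If $X$ is $(\Lambda,R)$-regular, then $\nu(B(x,s))$ is comparable to $(s/r)^n$ for $r\le s\le R/2$. So \eqref{eq:large} and \eqref{eq:vol} give the remaining volume bounds for $\rho$.

Finally, choose a diffeomorphism $\Psi$ with $d(f,\varrho\Psi)\le r$, and let $d_k(u,v)=\rho(\Psi\inv(u),\Psi\inv(v))$, where $r=r_k\to0$. By \eqref{eq:rho} these metrics converge as claimed, and we have proved (1) and (2). Under the hypotheses of (3), the first bound in \eqref{eq:vol} gives
\[
\Ha^n_{d_k}(\varrho\inv(K))\le Cr^n\nu(N_{2r}(K))\le Cc\inv\Ha^n(N_{3r}(K)).
\]
The right-hand side tends to $Cc\inv\Ha^n(K)$ as $r\to0$.
\end{proof}

Suppose from now on that $X$ is geodesic. Then Theorem \ref{thm:main}(2) gives
\begin{equation}\label{eq:lower}
d_g(u,v)\le Cd(f(u),f(v))+Cr.
\end{equation}
Together with \eqref{eq:rho}, this shows that $\rho$ and $d_g$ are $C$-bi-Lipschitz equivalent. Therefore all the estimates just proved for $\rho$ also hold for any Riemannian metric $\omega^2g$ with $C\inv\le\omega\le C$. It remains to choose $\omega$ so that the distances are nearly correct.

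\begin{lemma}\label{lem:arc}
Let $\gamma\colon[0,\ell]\to X$ be an isometric embedding, where $\ell\ge Cr$. There is a smooth $C$-bi-Lipschitz arc $c\colon[0,\ell]\to(M,d_g)$ with $d(fc,\gamma)\le Cr$.
\end{lemma}

\begin{proof}
Rescale so that $r=1$. Choose preimages of points spaced between $1/2$ and $1$ apart along $\gamma$, and join them by $g$-geodesics. By \eqref{eq:lower} and \eqref{eq:upper}, this gives a $C$-Lipschitz curve $\beta\colon[0,\ell]\to M$ with $d(f\beta,\gamma)\le C$, and
\[
|s-t|\le Cd_g(\beta(s),\beta(t))+C.
\]
So there is $C_1\ge1$ such that two points of $\beta$ at distance $a$ are joined along $\beta$ by a curve of length at most $C_1(a+1)$.

Let $\lambda\colon M\to[1,2C_1]$ be smooth, equal to $1$ on $\beta$ and to $2C_1$ outside $N_1(\beta)$. Let $c\colon[0,\ell']\to M$ be a shortest curve for $\lambda^2g$ from $\beta(0)$ to $\beta(\ell)$, parametrized by $g$-arc length. It is smooth and $2C_1$-bi-Lipschitz. If a maximal subarc outside $N_1(\beta)$ has $g$-length $a$, then comparison with a detour along $\beta$ gives $2C_1a\le4C_1+C_1(a+3)$, that is, $a\le7$.

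Hence there is $\theta\colon[0,\ell']\to[0,\ell]$ with $\theta(0)=0$, $\theta(\ell')=\ell$ and $d_g(c,\beta\theta)\le8$. It is a quasi-isometric embedding with constants bounded by $C$. Such a map is strictly increasing on a sufficiently coarse uniform subdivision of $[0,\ell']$, and so it lies within distance $C$ of a $C$-bi-Lipschitz diffeomorphism $\theta'$. The arc $c\circ\theta'^{-1}$ is as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:approx}(4)]
Let $\eps>0$ and choose a finite $\eps$-dense set in $X$. There is a finite graph $\Gamma\subset X$ with geodesic edges that contains a geodesic between any two points of this set. To build it, add the geodesics one at a time, letting a new geodesic follow an existing edge from the first to the last point at which it meets that edge. Include the chosen points among the vertices, and remove from $\Gamma$ small neighborhoods of the vertices, of total length less than $\eps$. What remains are disjoint geodesic segments $\gamma_1,\dots,\gamma_l$.

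Take $r$ so small that Lemma \ref{lem:arc} applies to each $\gamma_j$, that the resulting arcs $c_j$ are at mutual $g$-distance at least $r$, and that $(l+1)r\le\eps$. Define $F'(c_j(t))=\gamma_j(t)$. Put $F'=f$ on a maximal $r$-separated set of points at distance at least $r$ from the arcs. By Lemma \ref{lem:arc} and \eqref{eq:upper}, $F'$ is $C$-Lipschitz. Extend it to an $L$-Lipschitz map $F'\colon(M,g)\to\ell^\infty$, where $L\le C$ is chosen to exceed all values $1/|c_j'|_g$. Then $\|F'-f\|\le Cr$.

Let $\omega_\infty$ equal $1/|c_j'(t)|_g$ at $c_j(t)$, and $L$ off the arcs. Let $d_\infty$ be the length metric defined by this weight. The length of the image under $F'$ of a Lipschitz curve is at most the weighted length of that curve. Hence
\[
d_\infty(u,v)\ge d(f(u),f(v))-Cr.
\]
For the opposite bound, take a geodesic in $\Gamma$ between vertices that are $\eps$-close to $f(u)$ and $f(v)$. Replace each segment $\gamma_j$ on it by $c_j$, whose weighted length is the length of $\gamma_j$, and bridge the gaps using \eqref{eq:lower}. This gives
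\[
d_\infty(u,v)\le d(f(u),f(v))+C\eps+C(l+1)r.
\]

The function $\omega_\infty$ is lower semicontinuous. So it is an increasing limit of smooth functions $\omega_m$ with values in $[C\inv,L]$. By the Arzel\`a--Ascoli theorem and monotone convergence, the distances of $\omega_m^2g$ increase to $d_\infty$. They are uniformly Lipschitz, so the convergence is uniform. For large $m$ the distance of $\omega_m^2g$ thus differs from $d(f(u),f(v))$ by at most $C\eps$. Transporting this metric by $\Psi$ as before and letting $\eps\to0$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:closure}]
The implication (2)$\implies$(1) is contained in Theorem \ref{thm:approx}. Conversely, let $X$ be the limit of manifolds $M_i$ as in (1). Then $X$ is geodesic, and Ahlfors regularity and the LLC condition pass to the limit; see \cite{P} and \cite[Section 2]{Da}. By Theorem \ref{thm:res}(1) there is a resolution $p\colon Z\to X$ of dimension $n$. The proof of Lemma \ref{lem:approxres} gives an approximate resolution $M_i\to X$. Proposition \ref{prop:stable} with $U=X$ then gives embeddings $Z\to M_i$ for large $i$. These are homeomorphisms, so $Z$ has a smooth structure.
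\end{proof}

\appendix
\section{Two examples}\label{sec:examples}

\subsection*{Theorem \ref{thm:main} fails for $n=4$}
Let $X$ be the K3 surface with a fixed Riemannian metric. There are infinitely many pairwise non-diffeomorphic smooth manifolds $M_j$ homeomorphic to $X$; see \cite{GS}. Suppose the theorem held for $n=4$, and apply it to homeomorphisms $M_j\to X$ at one fixed scale $r$. By (1) and (2), the $M_j$ would carry metrics with uniform bounds on curvature, injectivity radius and diameter. This contradicts Cheeger's finiteness theorem.

\subsection*{The inverse of $f$ cannot be controlled}
This phenomenon was found by Semmes \cite{S2} in dimension three. For $n\ge5$ it can be deduced from Theorem \ref{thm:approx}. Take a compact contractible smooth $n$-manifold whose boundary $\Sigma$ is not simply connected \cite{K}, and let $M$ be its double. Collapsing the two components of the complement of an open collar of $\Sigma$ gives a cell-like map from $M$ onto the suspension $X$ of $\Sigma$. With a polyhedral metric, $X$ is geodesic, Ahlfors $n$-regular and LLC, but it is not a manifold.

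By Theorem \ref{thm:approx}, $X$ is a limit of Riemannian manifolds $X_k$ that are $(\Lambda,R)$-regular for fixed $\Lambda$ and $R$. Suppose that Theorem \ref{thm:main} held for the $X_k$ with homeomorphisms $f_k\colon(M,g_{r,k})\to X_k$ whose inverses are equicontinuous, where $r=R/C$. By the Cheeger--Gromov and Arzel\`a--Ascoli theorems, a subsequence would converge to a homeomorphism from a closed manifold onto $X$. This is impossible.

\begin{thebibliography}{99}

\bibitem{BLW} A. Bartels, W. L\"uck, and S. Weinberger, \emph{On hyperbolic groups with spheres as boundary}, J. Differential Geom. 86 (2010).

\bibitem{BMW} G. Basso, D. Marti, and S. Wenger, \emph{Geometric and analytic structures on metric spaces homeomorphic to a manifold}, arXiv:2303.13490.

\bibitem{BK} M. Bonk and B. Kleiner, \emph{Quasisymmetric parametrizations of two-dimensional metric spheres}, Invent. Math. 150 (2002).

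\bibitem{BS} M. Bonk and O. Schramm, \emph{Embeddings of Gromov hyperbolic spaces}, Geom. Funct. Anal. 10 (2000).

\bibitem{C} S. Cattalani, \emph{Smooth approximations of quasispheres}, arXiv:2503.09253.

\bibitem{CF} T. A. Chapman and S. Ferry, \emph{Approximating homotopy equivalences by homeomorphisms}, Amer. J. Math. 101 (1979).

\bibitem{CK} J. Cheeger and J. M. Kister, \emph{Counting topological manifolds}, Topology 9 (1970).

\bibitem{D} R. J. Daverman, \emph{Decompositions of manifolds}, Academic Press, 1986.

\bibitem{Da} G. C. David, \emph{Bi-Lipschitz pieces between manifolds}, Rev. Mat. Iberoam. 32 (2016).

\bibitem{EK} R. D. Edwards and R. C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971).

\bibitem{FO} S. Ferry and B. Okun, \emph{Approximating topological metrics by Riemannian metrics}, Proc. Amer. Math. Soc. 123 (1995).

\bibitem{GS} R. Gompf and A. Stipsicz, \emph{$4$-manifolds and Kirby calculus}, Amer. Math. Soc., 1999.

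\bibitem{GPW} K. Grove, P. Petersen, and J.-Y. Wu, \emph{Geometric finiteness theorems via controlled topology}, Invent. Math. 99 (1990); erratum, ibid. 104 (1991).

\bibitem{HW} J. Heinonen and J.-M. Wu, \emph{Quasisymmetric nonparametrization and spaces associated with the Whitehead continuum}, Geom. Topol. 14 (2010).

\bibitem{K} M. Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969).

\bibitem{KM} M. Kervaire and J. Milnor, \emph{Groups of homotopy spheres I}, Ann. of Math. 77 (1963).

\bibitem{KS} R. C. Kirby and L. C. Siebenmann, \emph{Foundational essays on topological manifolds, smoothings, and triangulations}, Ann. of Math. Studies 88, 1977.

\bibitem{L} R. C. Lacher, \emph{Cell-like mappings and their generalizations}, Bull. Amer. Math. Soc. 83 (1977).

\bibitem{MS} D. Marti and E. Soultanis, \emph{Characterization of metric spaces with a metric fundamental class}, arXiv:2412.15794.

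\bibitem{MW} D. Meier and S. Wenger, \emph{Quasiconformal almost parametrizations of metric surfaces}, J. Eur. Math. Soc. (2025).

\bibitem{N} D. Ntalampekos, \emph{Characterization of quasispheres via smooth approximation}, arXiv:2502.10006.

\bibitem{NR1} D. Ntalampekos and M. Romney, \emph{Polyhedral approximation of metric surfaces and applications to uniformization}, Duke Math. J. 172 (2023).

\bibitem{NR2} D. Ntalampekos and M. Romney, \emph{Polyhedral approximation and uniformization for non-length surfaces}, arXiv:2206.01128.

\bibitem{PV} P. Pankka and V. Vellis, \emph{Quasiconformal non-parametrizability of almost smooth spheres}, arXiv:1505.05293.

\bibitem{P} P. Petersen, \emph{A finiteness theorem for metric spaces}, J. Differential Geom. 31 (1990).

\bibitem{Q1} F. Quinn, \emph{Ends of maps, I}, Ann. of Math. 110 (1979).

\bibitem{Q2} F. Quinn, \emph{An obstruction to the resolution of homology manifolds}, Michigan Math. J. 34 (1987).

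\bibitem{S1} S. Semmes, \emph{Finding curves on general spaces through quantitative topology, with applications to Sobolev and Poincar\'e inequalities}, Selecta Math. 2 (1996).

\bibitem{S2} S. Semmes, \emph{Good metric spaces without good parameterizations}, Rev. Mat. Iberoam. 12 (1996).

\bibitem{TV} P. Tukia and J. V\"ais\"al\"a, \emph{Quasiconformal extension from dimension $n$ to $n+1$}, Ann. of Math. 115 (1982).

\end{thebibliography}
\end{document}
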